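\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\gb}{\overline{g}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\Rh}{\widehat{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The Penrose Inequality with a Chern-Simons Term]{The Penrose Inequality for Charged Black Holes with Magnetic Fields and a Chern-Simons Term}
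\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp charged Penrose inequality for five-dimensional Einstein-Maxwell-Chern-Simons theory, including minimal supergravity, with no symmetry, maximality or spin assumption. For initial data without magnetic flux, the inequality and the Bogomol'nyi bound $m\geq|Q|$ hold if and only if the Chern-Simons coupling does not exceed its supergravity value. This confirms a threshold suggested by Gauntlett, Myers and Townsend. The same argument gives the inequality for the full Einstein-Maxwell equations, with an arbitrary magnetic field, in higher dimensions. The main tool is a Jang deformation twisted by the magnetic potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If weak cosmic censorship is true, an isolated system containing a trapped surface should settle down to a stationary black hole, losing mass and gaining horizon area on the way. Penrose \cite{Pen} observed that this picture can be tested on a single Cauchy surface, since it predicts a lower bound for the mass in terms of the area needed to enclose the trapped region. When electric charge is conserved, the natural model for the final state is the Reissner-Nordstr\"om solution. In $n$ space dimensions the prediction is then
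\begin{equation}\label{PI}
m\geq|Q|,\qquad \rho\leq m+\sqrt{m^2-Q^2},\qquad\text{where }\ \rho=\Big(\frac{\cA}{\omega_{n-1}}\Big)^{\frac{n-2}{n-1}}.
\end{equation}
Here $m=(E_{ADM}^2-|P_{ADM}|^2)^{1/2}$, $Q$ is the total charge, $\cA$ is the least enclosing area, and $\omega_{n-1}=|\mathbb S^{n-1}|$. For $\rho\geq|Q|$ this says $m\geq\frac12(\rho+Q^2/\rho)$.

For time-symmetric data with $n=3$, \eqref{PI} is due to Jang \cite{Ja} and Huisken and Ilmanen \cite{HI} for one black hole, and to Khuri, Weinstein and Yamada \cite{KWY} for several. Disconzi and Khuri \cite{DK}, following Bray and Khuri \cite{BK}, proposed to treat general data by a charged Jang deformation, and assumed that the resulting coupled system has a solution. Special classes of data are treated in \cite{BDKS,Do}. Recent preprints of OpenAI prove the uncharged inequality in all dimensions \cite{O1}, and prove \eqref{PI} for $n=3$ \cite{O2} and for purely electric data with $n\geq4$ \cite{O3}.

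For $n=4$ the Maxwell action admits a Chern-Simons term, and Gauss' law becomes
\begin{equation}\label{gauss}
\dd E=2\lambda*(B\wedge B),\qquad dB=0,
\end{equation}
where $B$ is the magnetic $2$-form. The value $|\lambda|=1$ is minimal supergravity. The magnetic field now carries charge. Reissner-Nordstr\"om is a solution for every $\lambda$, but it need no longer be the lightest black hole of its charge. Gibbons, Kastor, London, Townsend and Traschen \cite{GKLTT} derived $m\geq|Q|$ from a spinor identity which requires $|\lambda|=1$. Gauntlett, Myers and Townsend \cite{GMT} asked what happens for other couplings, and suggested that beyond the supergravity value rotation can lower the mass. Numerical evidence for this was found by Kunz and Navarro-L\'erida \cite{KN}.

Our results are the following. The hypotheses are made precise in Section \ref{deformation}, and $\lambda=0$ is understood when $n\neq4$.

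\begin{theorem}\label{main}
Let $(\cM^n,g,k,E,B)$, $n\geq4$, be an asymptotically flat initial data set with weakly trapped boundary. Assume \eqref{gauss}, and that the non-electromagnetic matter satisfies the dominant energy condition. Suppose that $|\lambda|\leq\frac12$, or that $|\lambda|\leq1$ and $B$ is exact. Then $E_{ADM}>|P_{ADM}|$ and \eqref{PI} holds.
\end{theorem}

\begin{theorem}\label{counter}
For every $|\lambda|>1$ there is an asymptotically flat solution of the Einstein-Maxwell-Chern-Simons constraints on the complement of a ball in $\RR^4$, with no other matter, with $B$ exact and with outermost apparent horizon boundary, such that $0<m<|Q|$.
\end{theorem}

Thus for data without magnetic flux, in particular when $H^2(\cM;\RR)=0$, supergravity is exactly the threshold for both inequalities in \eqref{PI}. Theorem \ref{main} is sharp, since the static Reissner-Nordstr\"om slices give equality. We do not classify the cases of equality, and we leave open the case of nonzero magnetic flux with $\frac12<|\lambda|\leq1$.

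For $n\leq7$ we reduce Theorem \ref{main} to the Riemannian Penrose inequality of Bray and Lee \cite{BL}, and no result of \cite{O1,O2,O3} is used. For $n\geq8$ the last step uses the uncharged theorem of the preprint \cite{O1}.

The method owes much to \cite{O1,O3}. We take from them the idea of coupling the generalized Jang equation to a conformal factor, which is held above a floor by a small source in a divergence equation. For $E=B=0$ our system is a variant of theirs, and no novelty is claimed for its form. The preparation of the end, the conversion of charge into a decrease of mass, and the use of an umbilic second fundamental form to cut off the interior also come from these papers. A compactly supported magnetic field appears in \cite{O3} as an auxiliary device, and is discarded there by completing a square.

When $\lambda\neq0$ it cannot be discarded, because the electric flux is no longer conserved. We instead build $E$ and $B$ into the system. With a static comparison spacetime this reaches $|\lambda|\leq\frac12$. To go further we replace the differential $df$ of the Jang graph by $df-4A$, where $B=dA$, so that the comparison spacetime rotates. This is suggested by the supersymmetric rotating black holes \cite{BMPV,GMT}, whose Maxwell potential is parallel to the Killing $1$-form. (Stationary comparison spacetimes were used by Cha and Khuri \cite{CK} in axial symmetry.) The rotation costs some scalar curvature, but it cancels enough of the Chern-Simons charge to reach $|\lambda|=1$.

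The deformation is constructed in Section \ref{deformation} and the coupled system is solved in Section \ref{existence}. The two theorems are proved in Sections \ref{proof} and \ref{example}. The appendix contains the preparation of the end.

\section{Twisted Jang Deformation\label{deformation}}

\subsection{Initial data}
Throughout,
\[
\ell=n-1,\qquad j=\tfrac{n-2}{2},\qquad \kappa=\ell j .
\]
The manifold $\cM$ is connected and oriented, has nonempty compact boundary, and is the union of a compact set and one Euclidean end. All fields are smooth, and $r\geq1$ is a smooth function equal to $|x|$ in the end. Put
\[
2\mu=R_g+(\tr k)^2-|k|^2,\qquad J=\dd(k-(\tr k)g).
\]
Asymptotic flatness means that $\mu,J\in L^1$ and, for some $j<q\leq n-2$,
\[
g_{ij}-\delta_{ij}=O_2(r^{-q}),\qquad k=O_1(r^{-q-1}),\qquad E,B=O(r^{-q-1}).
\]
The quantities $2\ell\omega_{n-1}E_{ADM}$, $\ell\omega_{n-1}P_{ADM}$ and $\omega_{n-1}Q$ are the fluxes at infinity of $\partial_ig_{il}-\partial_lg_{ii}$, of $k-(\tr k)g$, and of $E$. We use the exterior algebra norm on forms. The energy condition is
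\[
\fd:=\mu-\kappa(|E|^2+|B|^2)-|J-2\kappa B(\cdot,E)|\geq0 .
\]
Note that $\fd$ is the minimum over $|w|\leq1$ of
\begin{equation}\label{dec}
\mu-J(w)-\kappa\big(|E|^2+|B|^2-2B(w,E)\big).
\end{equation}
The boundary is weakly trapped if each component has a sign $\varsigma=\pm1$ with $H+\varsigma\tr_{\partial\cM}k\leq0$, where the normal $\nu$ points towards infinity. Finally, $\cA$ is the infimum of the boundary areas of smooth connected closed domains in $\cM$ which contain a neighborhood of infinity. Portions of boundary lying in $\partial\cM$ are counted.

We call the data \emph{prepared} if $\fd>0$, the trapping inequalities are strict, $k$ and $B$ have compact support, and
\[
g_{ij}-\delta_{ij}=O_\infty(r^{2-n}),\qquad E=O_\infty(r^{1-n}),\qquad R_g=O(r^{-n-1/2}).
\]
By Proposition \ref{prep} it will suffice to treat prepared data. Inequality \eqref{PI} is equivalent to
\begin{equation}\label{linear}
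m\geq\Phi|Q|+\tfrac12(1-\Phi^2)\rho\qquad\text{for all }0<\Phi<1,
\end{equation}
as one sees by maximizing in $\Phi$. After changing the signs of $E,B,\lambda$ if necessary, $Q\geq0$.

Set $\vartheta=0$ if $|\lambda|\leq\frac12$ and $\vartheta=2$ otherwise. If $\vartheta=2$, then $n=4$ and $B=dA$. For prepared data we take $A$ with compact support, which is possible because the end is simply connected. If $\vartheta=0$ put $A=0$.

\subsection{The profile functions}
The deformation depends on four functions $\phi,\psi>0$ and $b,\beta$ of a variable $t>0$. Associate with them
\begin{gather*}
N=\frac{\phi'}{\phi},\quad K=\frac{\psi'}{\psi},\quad M=K-N,\quad a=\frac{b'}{2\kappa\psi},\quad\gamma=\vartheta\phi,\\
a_*=\frac{2\kappa a-M\gamma}{2(\kappa-\gamma^2)},\qquad D=2\lambda b-2\vartheta\beta,
\end{gather*}
and
\begin{gather*}
\Delta_1=\ell(K-j)-\kappa a^2,\qquad
\Delta_2=\ell(K-j)-\frac{\ell(K+N)^2}{4(\ell+N)},\\
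\Delta_3=\ell(K-j)-\tfrac14M^2-(\kappa-\gamma^2)a_*^2 .
\end{gather*}

\begin{lemma}\label{profile}
Let $0<\eta<\Phi<1$ and define $t_\infty$ by $e^{-2jt_\infty}=1-\Phi^2$. There are smooth $\phi,\psi,b,\beta$ and a number $T$ such that:
\begin{enumerate}
\item[(a)] $N\geq0$, $K>j$, $\gamma<1$, $\Delta_1,\Delta_2,\Delta_3\geq0$, and
\[
\beta'=2a_*\phi D,\qquad \sup\frac{|D|}{(\kappa-\gamma^2)\psi}<1;
\]
\item[(b)] for small $t$, $b=\beta=0$ and $\phi,\psi$ are constant multiples of $t^{2n+4}$;
\item[(c)] for $t\geq T$, $(N,K,a)=(0,\ell,0)$ and $\Delta_1,\Delta_2,\Delta_3\geq2$;
\item[(d)] $b(t_\infty)\geq(\Phi-\eta)\ell\psi(t_\infty)$.
\end{enumerate}
The same functions, with $\beta$ scaled in proportion to the coupling, serve for all couplings with ratio to $\lambda$ close to $1$.
\end{lemma}

\begin{proof}
Let $X=e^{2jt}$ and $U=1+\vartheta(X-1)$. We begin with the model
\[
\psi_0=\sqrt{X(X-1)},\qquad\phi_0=\psi_0/U,\qquad b_0=\ell(X-1).
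\]
Here $\phi_0$ is increasing, $K-j=jX/(X-1)$, $a=X/\psi_0$ and $M=2\gamma a\in[0,4j]$. Hence $a_*=a$ and $\Delta_1=\Delta_3=0$. In general $\Delta_2\geq0$ is equivalent to
\[
M(M-4j)\leq4\big((\ell-j)K-\ell j\big),
\]
which holds whenever $0\leq M\leq4j$ and $K\geq2j$.

The equation for $\beta$ gives
\begin{equation}\label{Deq}
D'=2\lambda b'-4\gamma a_*D.
\end{equation}
If $\lambda=0$ take $\beta=0$. Otherwise $n=4$ and $\kappa=3$. For $\vartheta=0$ the model solution of \eqref{Deq} is $D_0=6\lambda(X-1)$, and $|D_0|<3\psi_0$ as $|\lambda|\leq\frac12$. For $\vartheta=2$ we have
\[
D_0=\lambda\frac{U^3-1}{U^2},\qquad \psi_0=\tfrac12\sqrt{U^2-1},\qquad\gamma^2=1-U^{-2}.
\]
Then $|D_0|<(3-\gamma^2)\psi_0$ for $|\lambda|\leq1$, because
\[
(2U^2+1)^2(U^2-1)-4(U^3-1)^2=8U^3-3U^2-5>0\quad\text{for }U>1 .
\]
In both cases $D_0/\psi_0\to0$ as $t\to0$.

We keep $\phi_0,\psi_0,b_0'$ on an interval $[t_1,t_2]$ containing $t_\infty$, and modify them outside by prescribing $(N,K,a)$. For fixed $\gamma$ each $\Delta_i$ is concave in $(N,K,a)$. The $\Delta_i$ are nonnegative at $(N,N,0)$ if $N\geq2j$, and at $(N,\ell,0)$ if $0\leq N\leq\ell$. At $(0,\ell,0)$ they are at least $\ell(\ell+2)/4$, except that for $\vartheta=2$ we only have $\Delta_3\geq6-\frac{27}{8}>2$.

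Choose $t_2$ so large that $N_0=\phi_0'/\phi_0\leq\ell$ beyond $t_2$. On a short interval $[t_2,T]$ pass by convex combinations first to $(N_0,\ell,0)$ and then to $(0,\ell,0)$. For small $t_1$, pass in the same way to $(N_0,N_0,0)$ as $t$ decreases from $t_1$ to $t_1/2$, and then raise $N=K$ to $(2n+4)/t$. Define $b$ and $\beta$ by their differential equations, starting from zero.

On $[t_1/2,t_1]$ we have $b,D=O(t_1)$, while $\psi$ is comparable to $\sqrt{t_1}$. On $[t_1,t_2]$ both $b-b_0$ and $D-D_0$ are $O(t_1)$. This gives (d), and also the strict bound for $D$ on $(0,T]$ when $t_1$ and $T-t_2$ are small. Beyond $T$, $\gamma$ is constant and $|D'|=2\ell\gamma^2|D|/(\kappa-\gamma^2)\leq\ell|D|$, so $|D|/\psi$ does not increase. The last assertion holds because the bound for $D$ is strict.
\end{proof}

\subsection{The deformation}
Let $f$ and $t>0$ be functions on $\cM$, and evaluate the profiles at $t$. Define
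\[
\alpha=df-2\vartheta A,\qquad \gb=g+\phi^2\alpha\otimes\alpha,\qquad\gh=e^{2t}\gb .
\]
Thus $\gh\geq g$, and $\gb$ is the metric induced on the graph $x^0=f$ in
\begin{equation}\label{ambient}
\big(\cM\times\RR,\ g+\phi^2(dx^0-2\vartheta A)^2\big).
\end{equation}
Unmarked operations refer to $g$, which is also used to identify vectors with $1$-forms. Put
\begin{gather*}
s=\phi|\alpha|,\quad W=\sqrt{1+s^2},\quad w=\frac{\phi\alpha}{W},\quad v=|w|,\quad L=\psi W,\quad Z=\ell t+\log W,\\
\chi=\frac{\ell}{W^2(\ell+Nv^2)},\qquad \Pi=g^{-1}-\frac{\ell+N}{\ell+Nv^2}\,w\otimes w .
\end{gather*}
Write $w=ve$ with $|e|=1$, the direction being arbitrary where $w=0$. The symbol $\top$ denotes components in $e^\perp$. The tensor $\Pi$ has eigenvalue $1$ on $e^\perp$ and $\chi$ on $e$.

For $n=4$ define $Y$ by $\iota_Ydv_g=\alpha\wedge B$, so that $Y\perp e$. Otherwise let $Y=0$. With
\[
\sigma=\frac{\kappa a}{\ell(K-j)},\qquad\Gamma=(K+N)\sigma\chi W\langle E,w\rangle,\qquad F=\tau f,
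\]
where $\tau>0$ is a capillarity parameter as in \cite{SY}, the \emph{twisted Jang equation} is
\begin{equation}\label{jang}
\frac{\phi}{W}\Pi^{il}\nabla_i\alpha_l=F+G,\qquad G:=\Pi^{il}k_{il}-\Gamma .
\end{equation}
The associated flux is
\begin{equation}\label{V}
V=L\,\Pi\big(dZ-k(w,\cdot)\big)+L\Gamma w-bE-\beta Y .
\end{equation}

\begin{prop}\label{curv}
Suppose that \eqref{jang} holds. Wherever \eqref{gauss} holds, or $t$ is in the range of Lemma \ref{profile}(b), the scalar curvature of $\gh$ satisfies
\[
\tfrac12e^{2t}\Rh\geq\fd+F\tr k+w(F)+2\cdot\one_{t\geq T}|dt|_{\gb}^2-L^{-1}\dd V .
\]
\end{prop}

\begin{proof}
\emph{Step 1: an identity.} Consider the stationary spacetime $\gb-\phi^2(dx^0+\alpha)^2$. The slice $x^0=0$ has metric $g$, lapse $\phi W$ and shift $-\phi Ww$. Its second fundamental form is therefore
\[
h=\frac{\operatorname{sym}\nabla(\phi Ww)}{\phi W}=\frac{\phi\operatorname{sym}\nabla\alpha+d\phi\otimes\alpha+\alpha\otimes d\phi}{W}.
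\]
Evaluate the Einstein tensor on $\partial_0/(\phi W)$ and the unit normal of the slice, once by the Gauss-Codazzi equations and once by the Kaluza-Klein formulas. This gives
\[
\mu_h-J_h(w)=\tfrac12\overline R+\tfrac34\phi^2|d\alpha|_{\gb}^2+\frac1{2\phi}\,\gb^{\,il}\alpha_l\,\overline\nabla^{c}\big(\phi^3(d\alpha)_{ci}\big),
\]
where $\mu_h,J_h$ are the densities of $(g,h)$. Now $\frac12\phi\,d\alpha=-\gamma B$, $\gb^{-1}\alpha=w/(\phi W)$ and $dv_{\gb}=Wdv_g$. Moving $\alpha$ inside the derivative, we get
\[
\tfrac12\overline R=\mu_h-J_h(w)-\gamma^2|B|_{\gb}^2-\frac{\dd(\phi\gamma B(w,\cdot))}{\phi W}.
\]
Let $p=h-k$ and $\pi=p-(\tr p)g$. Then
\begin{align*}
\mu_h-\mu&=-\langle h,\pi\rangle+\tfrac12\big(|p|^2-(\tr p)^2\big),\\
(J_h-J)(w)&=-\langle h,\pi\rangle+(\phi W)^{-1}\dd(\phi W\pi(w,\cdot)).
\end{align*}
For $\vartheta=0$ these formulas amount to the identity of Bray and Khuri \cite{BK}. We combine them with $\frac12e^{2t}\Rh=\frac12\overline R-\ell\overline\Delta t-\kappa|dt|_{\gb}^2$ and $\dd(\phi Ww)=\phi W\tr h$, and change the weight from $\phi W$ to $L$. The result is
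\begin{equation}\label{identity}
\begin{split}
\tfrac12e^{2t}\Rh={}&\mu-J(w)+\tfrac12\big(|p|^2-(\tr p)^2\big)+F\tr h+w(F)-\gamma^2|B|_{\gb}^2\\
&+\ell(N-j)|dt|_{\gb}^2+M\cX(t)-L^{-1}\dd(L\cX),
\end{split}
\end{equation}
where $\cX=\pi(w,\cdot)+Fw+\ell\,\gb^{-1}dt+\gamma W^{-1}B(w,\cdot)$.

\emph{Step 2: the flux.} Let $\xi=p(e,\cdot)^\top$, $z=\tr_\top p-F$, $t_\top=\nabla^\top t$ and $t_\perp=e(t)/W$. Then $\pi(w,\cdot)+Fw=v(\xi-ze)$, and
\begin{equation}\label{pform}
\tfrac12\big(|p|^2-(\tr p)^2\big)+F\tr p=|\xi|^2+\tfrac12|p^\top|^2-p_{ee}z-\tfrac12z^2+\tfrac12F^2 .
\end{equation}
Equation \eqref{jang} says that
\begin{equation}\label{z}
z=-\chi\big(p_{ee}-2Nst_\perp+(K+N)s\sigma E_e\big).
\end{equation}
Differentiating $W$ gives $d\log W=h(w,\cdot)-Nw(t)w+\gamma W^{-1}B(w,\cdot)$. Hence $\cX^\top=(dZ-k(w,\cdot))^\top$. By \eqref{z} and $\ell/W^2=\chi(\ell+Nv^2)$,
\[
\cX_e=-vz+\ell W^{-2}e(t)=\chi\big(e(Z)-k(w,e)\big)+\Gamma v .
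\]
Therefore $L\cX=V+bE+\beta Y$.

Put $E_1=E^\top/W$, $B_1=B(e,\cdot)/W$ and $B_2=B^\top$. For $n=4$ regard $B_2$ as a vector in $e^\perp$, through $e\wedge B\wedge\zeta=\langle B_2,\zeta\rangle dv_g$. Then $*(B\wedge B)=2W\langle B_1,B_2\rangle$. From \eqref{gauss}, $d\alpha=-2\vartheta B$ and $\beta'=2a_*\phi D$ we obtain
\begin{equation}\label{source}
\frac{\dd(bE+\beta Y)}{L}=2\kappa a\big(\langle E_1,t_\top\rangle+E_et_\perp\big)+\frac{2D}{\psi}\langle B_1-a_*vt_\top,B_2\rangle .
\end{equation}
In the range of Lemma \ref{profile}(b) both sides vanish.

\emph{Step 3: positivity.} We have $|B|_{\gb}^2=|B_1|^2+|B_2|^2$, $|dt|^2_{\gb}=|t_\top|^2+t_\perp^2$, and
\[
|E|^2+|B|^2-2B(w,E)=E_e^2+|B_1|^2+|B_2|^2+W^2|E_1-vB_1|^2 .
\]
Insert \eqref{dec}, \eqref{pform} and \eqref{source} in \eqref{identity}. This shows that $\frac12e^{2t}\Rh$ exceeds $\fd+F\tr k+w(F)-L^{-1}\dd V$ by at least $\mathcal Q_\top+\mathcal Q_\perp$, where
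\begin{align*}
\mathcal Q_\top={}&(\kappa-\gamma^2)(|B_1|^2+|B_2|^2)+\kappa W^2|E_1-vB_1|^2-2\kappa a\langle E_1,t_\top\rangle+|\xi|^2\\
&+Mv\langle\xi+\gamma B_1,t_\top\rangle+\ell(K-j)|t_\top|^2-\tfrac{2D}{\psi}\langle B_1-a_*vt_\top,B_2\rangle,\\
\mathcal Q_\perp={}&-p_{ee}z-\tfrac12z^2-Mszt_\perp+\ell(K-j)t_\perp^2-2\kappa aE_et_\perp+\kappa E_e^2 .
\end{align*}
Minimize $\mathcal Q_\top$ over $E_1$ and $\xi$. With $B_*=B_1-a_*vt_\top$ and $W^{-2}=1-v^2$,
\begin{align*}
\mathcal Q_\top\geq{}&(\kappa-\gamma^2)(|B_*|^2+|B_2|^2)-\tfrac{2D}{\psi}\langle B_*,B_2\rangle\\
&+\big((1-v^2)\Delta_1+v^2\Delta_3\big)|t_\top|^2 .
\end{align*}
The first line is nonnegative by the bound for $D$.

Let $t_*=t_\perp-\sigma E_e$. Since $\Delta_1\geq0$, the last three terms of $\mathcal Q_\perp$ sum to at least $\ell(K-j)t_*^2$. Eliminate $p_{ee}$ by \eqref{z}, and use $\chi^{-1}=1+s^2(\ell+N)/\ell$. Then
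\[
\mathcal Q_\perp\geq\frac{\ell+N}{\ell}s^2z^2-(K+N)szt_*+\ell(K-j)t_*^2\geq\Delta_2t_*^2 .
\]
For $t\geq T$ we have $t_*=t_\perp$, and Lemma \ref{profile} completes the proof.
\end{proof}

\section{Existence for the Coupled System\label{existence}}

\subsection{The boundary value problem}
Fix prepared data. We attach a collar to each boundary component and extend $g,k,E,B,A$, keeping $B=dA$ if $\vartheta=2$. Neither the energy condition nor \eqref{gauss} is required there. Call the result $\cM^+$, and let $d\geq-d_1$ be the signed distance to $\partial\cM$, positive in $\cM$.

We arrange that $k,E,B,A$ vanish near $\partial\cM^+=\{d=-d_1\}$, and that for some $d_0>0$ and $0<\delta<1$
\begin{equation}\label{collar}
H+\varsigma\tr_{\{d=\mathrm{const}\}}k\leq-5\delta\qquad\text{for }-d_1\leq d\leq d_0 .
\end{equation}
To do so, extend smoothly for a short distance. Multiply the tangential parts of $g$ and $k$ by a common function of $d$ which makes $H$ very negative near the new boundary, and cut off the fields there. Decrease $\delta$ so that $\delta|\tr k|\leq\fd/8$ on $\cM$.

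Let $\theta$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. For small $\ep>0$ put
\[
\tau=\ep^{2n+5},\qquad\cP=\Lambda\ep^{-1}e^{-\ep^2r}\theta(t/\ep),\qquad S=\tfrac12\tau\alpha(w)+\fd_0-\cP .
\]
The constant $\Lambda$ and the smooth compactly supported function $\fd_0\geq0$ are chosen below, independently of $\ep$. Note that $\tau/\phi(\ep)$ is a fixed multiple of $\ep$. On $\cM_R=\cM^+\cap\{r\leq R\}$ we couple \eqref{jang} to
\begin{equation}\label{div}
\dd V=LS,
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\begin{aligned}
F&=3\varsigma\delta,&\langle V,\nu\rangle&=-\psi\,\theta(t/\ep)&&\text{on }\partial\cM^+,\\
F&=0,&Z&=\ell t_\infty&&\text{on }\{r=R\}.
\end{aligned}
\end{equation}
The unknowns are $f$ and $Z>0$. They determine $t>0$ smoothly through $e^{2Z}=e^{2\ell t}(1+\phi(t)^2|\alpha|^2)$.

The next three lemmas concern smooth solutions with $t\geq\ep$. Except for Lemma \ref{height}(c), they hold uniformly when $k,E,B,A,\fd_0$ and the boundary values of $F$ are multiplied by a common factor in $[0,1]$.

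\subsection{A priori estimates}

\begin{lemma}\label{height}
For small $\ep$ and large $R$, with $C$ independent of $\ep,R,\Lambda,\fd_0$:
\begin{enumerate}
\item[(a)] $|F|\leq Cr^{-1/2}$;
\item[(b)] $|dF|\leq C$ on $\partial\cM^+$ and $|dF|\leq CR^{-3/2}$ on $\{r=R\}$;
\item[(c)] $|F|\geq2\delta$ on $\partial\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\phi$ and $(K+N)\sigma$ are bounded, and $|\Gamma|\leq Cv|E|/W$. So the maximum principle for \eqref{jang} gives $|F|\leq C$.

For $r\geq r_0$, with $r_0$ large, compare $\pm F$ with $C(r^{-1/2}-R^{-1/2})$. At a positive interior maximum of the difference, \eqref{jang} gives
\[
0<\pm F\leq vr^{-1}\big(-\ell+\tfrac32\chi+O(r^{-1})\big),
\]
which is impossible. This proves (a) and the second half of (b).

Near $\partial\cM^+$ we have $G=0$. Compare $\pm(F-3\varsigma\delta)$ with $C(d+d_1)$. At a positive interior maximum of the difference, $s\geq c/\ep$, so $\pm F\leq vH\leq-4\delta$. But there $\pm F>-3\delta$. This proves the rest of (b).

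For (c), fix a smooth $\zeta(d)$ with $\zeta'<0$, $\zeta(-d_1)=3\delta$, $\zeta(0)=2\delta$, and $\zeta(d_0)$ below the bound for $-|F|$. At a negative interior minimum of $\varsigma F-\zeta$ we have $df=\varsigma\tau^{-1}d\zeta$. Hence $W\to\infty$, $\chi\to0$ and $e\to-\varsigma\nabla d$ uniformly as $\ep\to0$. By \eqref{jang} and \eqref{collar}, $\varsigma F\geq5\delta-o(1)>\zeta$ at that point, a contradiction.
\end{proof}

By (a), a fixed compact set $\cK\subset\cM$ contains $\cM\cap\{|F|\geq\delta/4\}$. Choose $\fd_0$ positive on $\cK$, with $\fd_0\leq\fd/8$ on $\cM$.

\begin{lemma}\label{floor}
There is a $\Lambda$ such that $\min t>\ep$ whenever $\ep$ is small and $R\geq R(\ep)$.
\end{lemma}

\begin{proof}
Suppose that $t=\ep$ somewhere. On $\{r=R\}$, $t$ is close to $t_\infty$ by Lemma \ref{height}(b). On $\partial\cM^+$ we may take $e=\pm\nu$, and then $z=\pm vH-F$. Since $V=L\cX$ there, \eqref{bc} gives
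\[
\ell W^{-2}\partial_\nu t=-W^{-1}+v(vH\mp F)\leq-\sqrt{1-v^2}+\delta v(3-5v)<0,
\]
which cannot happen at a minimum. So the point is interior, with $dt=0$ and $\nabla^2t\geq0$.

Apply the Gauss equation to the graph in \eqref{ambient}. As $d\phi=0$, its second fundamental form is $h+O(\phi|d\alpha|)$ in the norm of $\gb$. Let $y$ be the trace of this form over $e^\perp$, and $y_\perp$ its component on the $\gb$-unit vector $e/W$. The ambient curvature contributes
\[
\tfrac12R_g-\Ric(w,w)-v^2\phi^{-1}\tr_\top\nabla^2\phi+O(|d\alpha|^2+|\nabla d\alpha|)
\]
to $\frac12\overline R$. Since $\nabla^2\phi\geq0$ and $\overline\Delta t\geq0$,
\begin{equation}\label{upper}
\tfrac12e^{2t}\Rh\leq\tfrac12R_g-\Ric(w,w)+yy_\perp+\tfrac12y^2+C(|d\alpha|^2+|\nabla d\alpha|).
\end{equation}
Recall that $d\alpha=-2\vartheta B$ is a fixed form. Equation \eqref{jang} says $y+\chi W^2y_\perp=O(1)$, and $1\leq(\chi W^2)^{-1}=1+Nv^2/\ell\leq C/\ep$. Thus
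\[
yy_\perp+\tfrac12y^2\leq(\chi W^2)^{-1}\big(C|y|-\tfrac12y^2\big)\leq C/\ep .
\]
On the other hand, Proposition \ref{curv} and \eqref{div} give $\frac12e^{2t}\Rh\geq\cP-C$. For any fixed $C_1$, a large $\Lambda$ therefore rules out the region $r\leq C_1\ep^{-2}$.

Outside this region $k,B,A,\fd_0$ vanish, so $y=z+F$ and $W^2y_\perp=p_{ee}=-z/\chi$. Subtracting \eqref{upper} from \eqref{identity}, and using \eqref{pform}, we find
\begin{align*}
0&\geq\frac{z^2}{\chi}+\frac{Nv^2}{\ell}z(z+F)+\Ric(w,w)+\tfrac12\tau\alpha(w)+\cP\\
&\geq v^2\Big(\frac{\tau}{2\phi(\ep)}-NF^2-|\Ric|\Big)+\cP .
\end{align*}
By Lemma \ref{height}(a), $NF^2+|\Ric|\leq C\ep/C_1$ here. So the bracket is nonnegative for a large fixed $C_1$. As $\cP>0$, this is a contradiction.
\end{proof}

\begin{lemma}\label{gradient}
We have $|df|+Z\leq C(\ep)$, independently of $R$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\ep$. Work on the set where $\varrho=|\alpha|>1$, and let $y=\log\varrho$. There $W$ is comparable to $\varrho$ and $\chi$ to $\varrho^{-2}$. Moreover $Z$, $\log\chi$ and $\log L$ are functions of $(y,t)$ with bounded first and second derivatives. Write $\|du\|^2=\Pi(du,du)$, so that $|e(u)|\leq C\varrho\|du\|$. Define the elliptic operator
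\[
\cL u=\dd_\top\nabla^\top u+\chi\,e(e(u)).
\]

Let $\II$ be the restriction of $\nabla e$ to $e^\perp$, and $H=\tr\II$. The antisymmetric part of $\II$ is bounded, and
\[
\nabla_ee=\nabla^\top y+\varrho^{-1}d\alpha(e,\cdot),\qquad e(H)=\dd(\nabla_ee)-\tr(\II^2)-\Ric(e,e).
\]
Equation \eqref{jang} reads $H+\chi e(y)=(F+G)/v$. For fixed $F$ the right side is a function of the point and of $(e,y,t)$, with bounded derivatives. Its derivatives in $y$ and $t$ are $O(\varrho^{-1})$, and the latter vanishes for $t\geq T$. Also $e(F)=\tau\varrho+O(1)$. Differentiating along $e$ therefore gives
\begin{equation}\label{Ly}
\cL y\geq\tau\varrho+\tfrac12|\II|^2-C\big(1+\|dy\|^2+\|dy\|\|dt\|+\one_{t\leq T}\|dt\|\big).
\end{equation}

Next, $V/L=\Pi\,dZ+\Xi$. The field $\Xi$ is a function of the same variables, bounded together with its derivatives, and $\langle\Xi,e\rangle$ and its derivatives are $O(\varrho^{-1})$. Expand \eqref{div} by the formula
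\[
\dd\mathcal V=\dd_\top\mathcal V^\top-\langle\mathcal V,\nabla_ee\rangle+e(\mathcal V_e)+H\mathcal V_e .
\]
Since $S\leq\frac12\tau\varrho+C$, we obtain
\begin{equation}\label{LZ}
\cL Z\leq\tfrac12\tau\varrho+C(1+\|dZ\|)(1+|\II|+\|dy\|+\|dt\|).
\end{equation}
By the chain rule,
\begin{equation}\label{Lt}
(\ell+Nv^2)\cL t=\cL Z-v^2\cL y+O(\|dy\|^2+\|dt\|^2).
\end{equation}

Consider an interior maximum of $y+C_2^{-1}e^{-C_2t}$, where $C_2\geq1$, and put $\varkappa=e^{-C_2t}\leq1$. There $dy=\varkappa\,dt$ and $0\geq\cL y-\varkappa\cL t+C_2\varkappa\|dt\|^2$. After substituting \eqref{Lt}, the coefficient of $\cL y$ lies in $[1,2]$ and that of $-\cL Z$ in $[0,\varkappa]$. Apply \eqref{Ly} and \eqref{LZ}, and absorb the terms linear in $|\II|$. This yields
\[
0\geq\tfrac12\tau\varrho+(C_2-C)\varkappa\|dt\|^2-C\one_{t\leq T}\|dt\|-C,
\]
with $C$ independent of $C_2$. The choice $C_2=C+1$ bounds $\varrho$ at this point. Together with Lemma \ref{height}(b), this bounds $df$ and $W$ everywhere.

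Now $\Pi$ is uniformly elliptic, $L$ is comparable to $e^Z$, and $|\Xi|\leq Cr^{1-n}$. For all large $l$ we have $t>2\ep$ on $\{Z>l\}$. On this set $S\geq0$ and the conormal datum in \eqref{bc} vanishes. Testing \eqref{div} with $(e^{-l}-e^{-Z})_+$ gives
\[
\int_{\{Z>l\}}|dZ|^2\leq C\int_{\{Z>l\}}r^{2-2n}\leq C\min\{1,|\{Z>l\}|\}.
\]
By the Sobolev inequality of $\cM^+$, for $l'>l$,
\[
(l'-l)^2|\{Z>l'\}|^{1-2/n}\leq C\min\{1,|\{Z>l\}|\}.
\]
Stampacchia's iteration now bounds $Z$.
\end{proof}

\subsection{Existence}

\begin{prop}\label{exist}
For small $\ep$, equations \eqref{jang} and \eqref{div} have a smooth solution on $\cM^+$ with $t\geq\ep$, which satisfies (a) and (c) of Lemma \ref{height}. The function $f$ decays exponentially with all derivatives, $t-t_\infty=O_\infty(r^{2-n})$, and $\Rh=O(r^{-n-1/2})$. With $c,C>0$ independent of $\ep$,
\begin{equation}\label{flux}
\lim_{R\to\infty}\int_{r=R}\langle V,\nu\rangle\geq c\,\ep^{2n+4}\,\mathcal I-C\ep,\qquad\mathcal I:=\int_\cK e^Zdv_g .
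\end{equation}
\end{prop}

\begin{proof}
\emph{Regularity.} By Lemma \ref{gradient}, \eqref{div} is a uniformly elliptic divergence equation for $Z$ with bounded coefficients and data. The De Giorgi-Nash and Caccioppoli estimates give, up to the boundary, a $C^{\upsilon}$ bound for $Z$ and
\[
\int_{B(x,l)}|dZ|\leq Cl^{n-1+\upsilon},\qquad l\leq1,
\]
for some $\upsilon\in(0,1)$.

Regard $w$ as a function of $(Z,\alpha)$. At fixed $Z$ we have $(\ell+Nv^2)dt+v^2d\log|\alpha|=0$, and hence $d\log v=\chi\,d\log|\alpha|$. So $\partial w/\partial\alpha=(\phi/W)\Pi$, and \eqref{jang} becomes
\[
\dd w=F+G+\langle\partial_Zw,\nabla Z\rangle .
\]
By the Morrey bound above, the last term is locally the divergence of a $C^\upsilon$ field, namely the gradient of its Newtonian potential. Thus $f$ solves a uniformly elliptic quasilinear divergence equation with H\"older dependence on the point. (We may modify the equation outside the known range of $df$.) The estimates of \cite{GG,Li} bound $df$ in a H\"older norm up to the boundary. Schauder estimates, applied alternately to the two equations, then bound all derivatives, uniformly in $R$.

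\emph{Degree.} Let $\mathcal U\subset C^{1,1/2}(\cM_R)\times C^{1/2}(\cM_R)$ be the open set of pairs $(f,Z)$ with $Z>0$, $\min t>\ep$, and norm below a large constant. Given a pair in $\overline{\mathcal U}$, freeze everything in \eqref{jang}, \eqref{div}, \eqref{bc} except $\nabla^2f$ and $F$ in \eqref{jang} and $dZ$ in \eqref{V}. Solving the two resulting linear problems defines a compact map, whose fixed points are smooth solutions.

Scale $k,E,B,A,\fd_0$ and the boundary values of $F$ to zero. By the estimates above, no fixed point meets $\partial\mathcal U$. Then scale $S$ and the conormal datum to zero. During this second homotopy a fixed point has $f=0$, the minimum principle gives $Z\geq\ell t_\infty$, and the upper bound for $Z$ is unchanged. The final map is the constant $(0,\ell t_\infty)\in\mathcal U$. So the Leray-Schauder degree is $1$ and a solution exists on $\cM_R$. We pass to a subsequential limit as $R\to\infty$.

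\emph{Asymptotics.} Far out, \eqref{jang} is a linear equation for $f$ with bounded coefficients and zeroth order term $-\tau f$. Barriers $Ce^{-cr}$ and interpolation give exponential decay, uniformly in $R$. Testing \eqref{div} with $Z-\ell t_\infty$ bounds $dZ$ in $L^2$, hence $Z-\ell t_\infty$ in $L^{2n/(n-2)}$. Therefore $t\to t_\infty$, and $\cP=0$ near infinity. There $u=\ell\int_{t_\infty}^t\psi$ satisfies
\[
\Delta u-\frac{b'}{\ell\psi}E(u)=O(e^{-cr}).
\]
The barrier $r^{2-n}-r^{3/2-n}$ and scaled Schauder estimates give the stated decay of $t$. Since $\Delta t=O(r^{2-2n})$, the decay of $\Rh$ follows.

\emph{Flux.} The left side of \eqref{flux} equals $\int LS-\int_{\partial\cM^+}\psi\,\theta(t/\ep)$, and the boundary term is $O(\ep^{2n+4})$. Where $\cP\neq0$, the ratio $\psi/\phi$ is a fixed constant and $L\alpha(w)=s^2\psi/\phi$. Using $W\leq1+s$ and minimizing in $s$,
\[
L\big(\tfrac12\tau\alpha(w)-\cP\big)\geq-C\big(\phi\cP+\tau^{-1}\phi^2\cP^2\big)\geq-C\ep^{2n+1}e^{-\ep^2r}.
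\]
The integral of the right side is $O(\ep)$. Finally $L\geq c\ep^{2n+4}e^Z$, and $\fd_0\geq c$ on $\cK$.
\end{proof}

\section{Proof of Theorem \ref{main}\label{proof}}

We use the following two results. In both, the manifold has one end and compact boundary, with $g_{ij}-\delta_{ij}=O_\infty(r^{2-n})$ and $R_g=O(r^{-n-1/2})$. Both conclude that $E_{ADM}\geq\frac12(\cA/\omega_{n-1})^{(n-2)/(n-1)}$.
\begin{itemize}
\item[(I)] (\cite{Bray,BL}, applied to the outermost minimal hypersurface.) This holds if $n\leq7$, $R_g\geq0$ and the boundary is minimal.
\item[(II)] (\cite[Theorem 1.3 and its corollary]{O1}, used only for $n\geq8$.) This holds if $\cA>0$, $k$ has compact support, $\mu\geq|J|$ and $H+\tr_{\partial\cM}k\leq0$.
\end{itemize}

Fix $\Phi$, $\eta$, the profiles and prepared data, and take the solution from Proposition \ref{exist}. In this section constants are independent of $\ep$.

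\subsection{Mass and curvature}
The mass of $e^{-2t_\infty}\gh$ is $\widehat m=m-\omega_{n-1}^{-1}\lim\int_{r=R}\partial_rt$. Near infinity $V=\ell\psi\nabla t-bE$ up to exponentially small terms. So \eqref{flux} and Lemma \ref{profile}(d) give
\begin{equation}\label{mass}
\widehat m\leq m-(\Phi-\eta)Q+C\ep-c\,\ep^{2n+4}\,\mathcal I .
\end{equation}

Choose a regular value $\delta_1\in(3\delta/4,\delta)$ of $|F|$, and let $\Omega$ be the unbounded component of $\{|F|<\delta_1\}$. By Lemma \ref{height}(c) its closure lies in the interior of $\cM$. Since $w(F)=\tau\alpha(w)+2\vartheta\tau A(w)$, Proposition \ref{curv} and \eqref{div} show that on $\Omega$, for small $\ep$,
\begin{equation}\label{positive}
\Rh\geq e^{-2t}\big(\fd+4\cdot\one_{t\geq T}|dt|_{\gb}^2\big).
\end{equation}
Also $|dF|_{\gb}\leq\tau/\phi+C\tau\leq C\ep$. Thus $\partial\Omega$ lies behind a long neck of positive scalar curvature, which shields it as in \cite{LUY}.

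Let $\sh_0\geq0$ be a smooth function of $|F|$ which vanishes for $|F|\leq\delta/2$, tends to infinity as $|F|\to\delta_1$, and has $|\sh_0'|\leq C(1+\sh_0^2)$. Let $\varpi(t)$ be smooth, constant for $t\leq T$, and comparable to $e^{-t}$, with $|\varpi'|\leq\varpi$. Then $\sh=\varpi\sh_0$ satisfies
\begin{equation}\label{shield}
2|d\sh|_{\gh}\leq C\ep(e^{-2t}+\sh^2)\one_\cK+2\sh e^{-t}\one_{t\geq T}|dt|_{\gb}\leq\sh^2+\tfrac12\Rh .
\end{equation}

We claim that for small $\ep$
\begin{equation}\label{goal}
m-(\Phi-\eta)Q+C\ep\geq\tfrac12e^{-2jt_\infty}\rho=\tfrac12(1-\Phi^2)\rho .
\end{equation}
For $n\geq8$, consider the data $(\gh,-\sh\gh/\ell)$. They satisfy $\mu\geq|J|$ by \eqref{shield}. Level sets of $|F|$ close to $\partial\Omega$ are trapped, since $\sh\to\infty$ there. As $\gh\geq g$, (II) and \eqref{mass} give \eqref{goal}.

\subsection{A minimal boundary}
Let $n\leq7$. In this subsection all operations refer to $\gh$. Minimize $|\partial\Omega'|+\int_{\Omega'}\sh$ over sets $\Omega'\subset\Omega$ which contain a neighborhood of infinity. Level sets near $\partial\Omega$ and large coordinate spheres are barriers. So a minimizer exists and has smooth compact boundary in $\Omega$; see \cite{CL} for this standard construction.

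Let $\Omega_*$ be its unbounded component and $\Sigma=\partial\Omega_*$. Then $H_\Sigma=\sh$. For a compactly supported Lipschitz function $\zeta\geq0$, compare with $\Omega_*\cap\{\zeta<l\}$ and integrate in $l$. This gives
\begin{equation}\label{trace}
\int_\Sigma\zeta\leq\int_{\Omega_*}\big(|d\zeta|-\sh\zeta\big).
\end{equation}
We have $|d\sh_0|\leq C\ep e^{-t}(1+\sh_0^2)\one_\cK$ and $e^{-t}dv_{\gh}=e^Zdv_g$. Taking $\zeta=\sh_0$ therefore yields
\begin{equation}\label{emission}
\int_\Sigma\sh\leq C\mathcal I .
\end{equation}

Put $c_n=4\ell/(\ell-1)$ and $\mathcal D(u)=\int_{\Omega_*}(c_n|du|^2+\Rh u^2)$. Taking $\zeta=\sh u^2$ in \eqref{trace}, and using \eqref{shield},
\begin{equation}\label{coercive}
2\int_\Sigma\sh u^2\leq\int_{\Omega_*}\big(4|du|^2+(2|d\sh|-\sh^2)u^2\big)\leq(1-\ell^{-1})\mathcal D(u).
\end{equation}
Hence $\mathcal D(u)-2\int_\Sigma\sh(u^2+2u)$ has a minimizer $u$ vanishing at infinity. Comparison with $|u|$ shows that $u\geq0$. It solves
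\[
c_n\Delta u=\Rh u\ \text{ in }\Omega_*,\qquad -c_n\partial_\nu u=2\sh(1+u)\ \text{ on }\Sigma,
\]
and $u=O_\infty(r^{2-n})$. The metric $\widetilde g=(1+u)^{4/(n-2)}\gh\geq g$ has nonnegative scalar curvature, and $\Sigma$ is minimal for it. The mass of $e^{-2t_\infty}\widetilde g$ is $\widehat m+C\mathcal F$, where $\mathcal F=-\lim\int_{r=R}\partial_\nu u$.

It remains to estimate $\mathcal F$, which we do with an Agmon weight. Let
\[
\Psi=\exp\big(c_1\ep^{-1}\min\{(\delta/2-|F|)_+,\delta/4\}\big).
\]
Then $\Psi=1$ on the support of $\sh$. By \eqref{positive}, $c_n|d\Psi|^2\leq\Rh\Psi^2/(2\ell)$ for a small fixed $c_1$. Test the equation with $\Psi^2u$ and use \eqref{coercive} twice:
\[
\frac{1}{2\ell}\mathcal D(\Psi u)\leq2\int_\Sigma\sh u\leq C\Big(\int_\Sigma\sh\Big)^{1/2}\mathcal D(\Psi u)^{1/2}.
\]
By \eqref{emission}, it follows that $\int\Psi^2|du|^2\leq C\mathcal I$.

Now test with a cutoff $\zeta(F)\geq0$ equal to $1$ for $|F|\leq\delta/4$ and to $0$ for $|F|\geq\delta/3$. On the support of $d\zeta$ we have $\Psi\geq e^{c/\ep}$, and $\int|d\zeta|^2\leq C\mathcal I$. Therefore
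\[
\mathcal F\leq\int|du||d\zeta|\leq Ce^{-c/\ep}\,\mathcal I .
\]
For small $\ep$ this is absorbed by the last term of \eqref{mass}, whatever the size of $\mathcal I$. Applying (I) to $(\Omega_*,e^{-2t_\infty}\widetilde g)$ proves \eqref{goal}.

\subsection{Conclusion}
Letting $\ep\to0$ in \eqref{goal} gives $m\geq(\Phi-\eta)Q+\frac12(1-\Phi^2)\rho$ for prepared data. For general data, first fix $\vartheta$ and the profiles. Then apply this inequality to the approximations of Proposition \ref{prep}, as the last sentence of Lemma \ref{profile} permits, and let $\eta\to0$. We obtain
\[
\sqrt{E'^2-|P_{ADM}|^2}\geq\Phi|Q|+\tfrac12(1-\Phi^2)\rho\qquad\text{for all }E'>\max\{E_{ADM},|P_{ADM}|\}.
\]

We have $\rho>0$. Indeed, the harmonic function equal to $0$ on $\partial\cM$ and $1$ at infinity has bounded gradient, and has the same positive flux through every enclosing hypersurface. If $E_{ADM}\leq|P_{ADM}|$, letting $E'\to|P_{ADM}|$ would give a contradiction. So $E_{ADM}>|P_{ADM}|$, and letting $E'\to E_{ADM}$ proves \eqref{linear}. \qed

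\section{Beyond the Supergravity Coupling\label{example}}

We prove Theorem \ref{counter} by adding a small rotation to the extremal Reissner-Nordstr\"om solution, with the profile of the black holes in \cite{BMPV}. Let $r=|x|$ on $\RR^4$, and from now on write $x=r^{-2}$. Let $\Theta$ be a unit Hopf $1$-form on $\mathbb S^3$. After a reflection if necessary, $\Theta\wedge d\Theta=-2\operatorname{sgn}(\lambda)\,dv_{\mathbb S^3}$. For small $\ep>0$ put
\[
a=\frac{\ep x}{1+x},\qquad q=1-4|\lambda|a^2,\qquad S=4\ep-6a+8|\lambda|a^3,
\]
and, for a positive function $u(x)$,
\begin{gather*}
g_{ij}=u^2\delta_{ij},\qquad k=\frac{S}{u^2r^3}(dr\otimes\Theta+\Theta\otimes dr),\\
E=\frac{q}{u^4r^3}\partial_r,\qquad B=d(a\Theta).
\end{gather*}
Then $\tr k=0$, and \eqref{gauss} holds with $Q=1$. Since $dS=-6q\,da$,
\[
J=u^{-4}r^{-3}(\partial_rS)\,\Theta=6B(\cdot,E).
\]
The remaining constraint $R_g=|k|^2+6(|E|^2+|B|^2)$ is the equation
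\begin{equation}\label{ode}
-4u''=\frac{q^2}{u^3}+\mathcal E,\qquad\mathcal E:=\frac{xS^2}{3u^5}+\frac4u\Big(xa'^2+\frac{a^2}{x}\Big),
\end{equation}
where primes denote $d/dx$.

Solve \eqref{ode} with $u(0)=1$ and $u'(0)=m/2>0$, where
\[
m^2=1-\tfrac43(|\lambda|-1)\ep^2 .
\]
The data are asymptotically flat, with $P_{ADM}=0$ and mass $m<Q$. We must show that they contain a horizon.

The function $I=4u'^2-q^2/u^2$ satisfies $I(0)=m^2-1$ and
\[
I'=-2u'\mathcal E+16|\lambda|\,q\,aa'/u^2 .
\]
As $\ep\to0$, $u\to\sqrt{1+x}$ smoothly on compact intervals. In the variable $y=x/(1+x)$, it follows that $\ep^{-2}(I(x_1)-I(0))$ tends to
\[
\int_0^{y(x_1)}\Big(16|\lambda|y(1-y)-12y\big(y-\tfrac23\big)^2-4y(1-y)^2-4y\Big)dy .
\]
As $x_1\to\infty$ this integral tends to $\frac83|\lambda|-\frac13-\frac13-2=\frac83(|\lambda|-1)$. So for every large $x_1$ we have $I(x_1)\geq(|\lambda|-1)\ep^2$ once $\ep$ is small.

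For $x\geq x_1$, as long as $I>0$ we have $(u^2)'>q\geq\frac12$, and so $u^2\geq x/2$. Concavity gives $0<u'\leq u/x$. Hence $I'\geq-C\ep^2x^{-2}$, with $C$ independent of $x_1$. If $x_1$ was chosen large, $I$ therefore stays above a positive constant. The solution then exists for all $x$ and grows linearly.

The area radius $u/\sqrt x$ thus tends to infinity both as $x\to0$ and as $x\to\infty$, and has a first critical point $x_0$. The tensor $k$ has zero trace on every coordinate sphere. So both null expansions vanish on $\{x=x_0\}$ and are positive on the spheres outside it. By the maximum principle it is an outermost apparent horizon, and $\{0<x\leq x_0\}$ is the required data set. \qed

\appendix
\section{Preparation of the End}

The argument follows the strategy of \cite{O1,O3}. The additional point is to cut off $B$ while preserving \eqref{gauss}.

\begin{prop}\label{prep}
Let the data be as in Theorem \ref{main}, and let $E'>\max\{E_{ADM},|P_{ADM}|\}$. There is a sequence of prepared data on $\cM$ satisfying \eqref{gauss} with coupling $(1+o(1))\lambda$. Their masses tend to $m'=(E'^2-|P_{ADM}|^2)^{1/2}$, their charges tend to $Q$, and their enclosing areas are at least $(1-o(1))\cA$. If $B$ is exact, so are the new magnetic fields.
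\end{prop}

\begin{proof}
\emph{Step 1: the model.} Fix a spacelike graph in Minkowski space which is a hyperplane through the origin, of velocity $P_{ADM}/E'$, on a large ball, and which is $\{x^0=0\}$ near infinity. A logarithmic cutoff provides one. Parametrize it by $\RR^n$, by a linear isometry on $\{r\leq3\}$ and by the identity near infinity.

Dilate it by a large factor $R$, and place it in the Schwarzschild spacetime of mass $m'$, using isotropic coordinates. The induced vacuum data $(g_S,k_S)$ are static near infinity. For $r\leq3R$ they agree with a boosted Schwarzschild end of energy-momentum $(E',P_{ADM})$.

\emph{Step 2: gluing.} Let $\mathsf L$ be the linearization of $(\mu,J)$ at flat data, so that $(\mu,J)=\mathsf L(g-\delta,k)+O(r^{-2q-2})$. Let $\mathsf D$ be the difference between $(g,k)$ and the boosted end, extended smoothly to $\RR^n$ across a fixed ball. Then $\mathsf{LD}\in L^1$, with integral $\ell\omega_{n-1}(E_{ADM}-E',0)$.

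Let $\zeta(r/R)$ be a cutoff equal to $1$ for $r\leq4R/3$ and to $0$ for $r\geq5R/3$. The commutator $\mathsf c=\mathsf L(\zeta\mathsf D)-\zeta\mathsf{LD}$ is $O_1(R^{-q-2})$, and is supported in the annulus $\{R<r<2R\}$. The cokernel of $\mathsf L$ consists of pairs of an affine function and a Euclidean Killing field. Against these, $\mathsf c$ has the same moments as $-\zeta\mathsf{LD}$. Its constant moments therefore tend to $\ell\omega_{n-1}(E'-E_{ADM},0)$, and its linear moments are $o(R)$. Hence
\[
\mathsf c=\mathsf c_0+(\mathsf c_1,0)+o(R^{-n}),
\]
where $\mathsf c_1\geq0$ is a radial bump and $\mathsf c_0=O_1(R^{-q-2})$ has no moments. All terms are supported in the annulus.

There is a smooth $\mathsf D'=(O_2(R^{-q}),O_1(R^{-q-1}))$, compactly supported in the annulus, with $\mathsf{LD}'=-\mathsf c_0$. To see this we use Bogovski\u\i's compactly supported inverse of the divergence, which gains one derivative in every $L^p$, $1<p<\infty$ \cite{CM}. After trace reversal, the two components of $\mathsf L$ are a double divergence and a divergence of symmetric tensors. For the first, invert the divergence twice and symmetrize. For the second, invert once to get $T^{il}$, and again to write $T^{[il]}=\partial_cS^{ilc}$ with $S^{ilc}=-S^{lic}$. Then $T^{(il)}+\partial_c(S^{icl}+S^{lci})$ is symmetric and has the same divergence as $T^{il}$. The vanishing moments are the conditions needed for these inversions.

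The data $(g_S,k_S)+\zeta\mathsf D+\mathsf D'$ agree with $(g,k)$ for $r\leq R$. Since $2q+2>n$, their densities on the annulus are $\zeta(\mu,J)+(\mathsf c_1,0)+o(R^{-n})$.

\emph{Step 3: the fields.} On the annulus $B=dA_R$ with $A_R=O(R^{-q})$. The form $\iota_Edv_g-2\lambda A_R\wedge B$ is closed. So it equals $Q_R\,dv_{\mathbb S^{n-1}}+dC_R$, with $C_R=O(R^{-q})$ and $Q_R\to Q$. For $r\geq R$ redefine
\[
B=d(\zeta A_R),\qquad\iota_Edv_g=Q_R\,dv_{\mathbb S^{n-1}}+d(\zeta C_R)+2\lambda\zeta A_R\wedge d(\zeta A_R).
\]
This preserves \eqref{gauss}. It preserves exactness because the annulus is simply connected. Now $\fd\geq0$ for $r\leq R$, and $\fd\geq-o(1)R^{-n}(R/r)^{n+1/2}$ for $r\geq R$.

\emph{Step 4: restoring the energy condition.} Replace $(g,k)$ by $(e^{2u}g,e^uk)$, keeping the forms $\iota_Edv_g$ and $B$ fixed. The densities, measured on corresponding unit balls, transform by
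\begin{equation}\label{conformal}
e^{2u}(\mu-J(w))_{\mathrm{new}}=\mu-J(w)-\ell\Delta u-\kappa|du|^2-\ell k(\nabla u,w).
\end{equation}
After the same multiplication by $e^{2u}$, the electromagnetic term in \eqref{dec} is the old one evaluated on $(e^{-2ju}E,e^{-u}B)$.

For a small fixed $\eta_0>0$ take
\[
u=-\eta_0R^{2-n}\int_0^{r/R}l^{1-n}\mathsf m(l)\,dl .
\]
Here $\mathsf m$ is smooth, with $\mathsf m=0$ for $l\leq\frac12$, $\mathsf m'>0$ for $l>\frac12$, and $\mathsf m'=l^{-3/2}$ for large $l$. We also require $\mathsf m'\geq C\mathsf m$, with $C$ large, on a bounded interval which reaches into the static region. For large $R$ the terms added in \eqref{conformal} are then at least $c\eta_0R^{-n}l^{1-n}\mathsf m'(l)$, where $l=r/R$. This dominates both the deficit in Step 3 and the change $O(|u|r^{-2q-2})$ of the electromagnetic term. So $\fd\geq0$ again, and the mass is $m'+O(\eta_0)$.

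The new metric $g_R$ equals $g$ for $r\leq R/2$, and is uniformly comparable to the Euclidean metric beyond. Take a radial diffeomorphism which does not increase Euclidean lengths, is the identity for $r\leq\sqrt R$, and is multiplication by a small fixed constant for $r\geq R/2$. It pulls $g$ back to a metric at most $(1+o(1))g_R$. This proves the area comparison.

\emph{Step 5: strict inequalities.} Solve $\Delta y=c\,r^{-n-1/2}$ with $y=0$ on $\partial\cM$ and $y\to1$ at infinity. For small $c>0$, Hopf's lemma for the case $c=0$ gives $\partial_\nu y>0$. Put $u=\eta_2(e^{C}-e^{Cy})$. As $k$ has compact support, for large $C$ and small $\eta_2$ the terms added in \eqref{conformal} are at least $c\eta_2r^{-n-1/2}$. The boundary becomes strictly trapped, because $\partial_\nu u<0$.

Finally multiply $E$ and $B$ by $1-\eta_1$, which divides $\lambda$ by $1-\eta_1$. The electromagnetic term in \eqref{dec} is a nonnegative quadratic form in $(E,B)$. By the Cauchy-Schwarz inequality, the two changes together increase it by at most $C\eta_1^{-1}\eta_2^2r^{2-2n}$. So $\fd>0$ when $\eta_2\ll\eta_1$, and the data are prepared. Letting $\eta_2,\eta_1\to0$, then $R\to\infty$, and then $\eta_0\to0$ gives the required sequence.
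\end{proof}

\end{document}
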